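\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{On the main gap for stable metric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{subclaim}[theorem]{Subclaim}

\newcommand{\proof}{\noindent\textbf{Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\ind}{\mathrel{\raise0.2ex\hbox{\ooalign{\hidewidth$\vert$\hidewidth\cr\raise-0.9ex\hbox{$\smile$}}}}}
\newcommand{\dom}{\unrhd}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\stp}{stp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\Cb}{Cb}
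\DeclareMathOperator{\supp}{supp}

\begin{document}
\maketitle

\begin{abstract}
We prove a main gap theorem for the $(2^{|T|})^+$-saturated models of a stable theory $T$ in continuous logic. Either $T$ has the maximal number of such models in every large density character $\lambda=\lambda^{2^{|T|}}$, or all of them decompose along well-founded independent trees of bounded rank, and their number in $\aleph_\alpha$ is bounded in terms of $|\alpha|$. The language is arbitrary and regular types are not assumed to exist. Classical stable theories in uncountable languages are a special case.
\end{abstract}

\section{Introduction}

Shelah proved that the $\aleph_\epsilon$-saturated models of a superstable theory obey a dichotomy, known as the main gap [Sh1, Chapter X] (see also [HM]). Either there are $2^\lambda$ of them in every large cardinality $\lambda$, or each is prime over a well-founded independent tree of small submodels, and their number in $\aleph_\alpha$ is bounded in terms of $|\alpha|$. The proof rests on regular types.

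A stable theory need not have enough regular types. In 1995 Hart, Pillay and Starchenko obtained the main gap for the sufficiently saturated models of 1-based theories [HPS]. The extension to general stable theories appears in Shelah's list of problems [Sh2, \S4]. In 2006 Laskowski and Shelah characterized the stable theories whose fully saturated models have decompositions [LS1]. They later singled out the existence of regular types as the main difficulty for models that are only partly saturated [LS2]. Their sharpest results need a countable language.

For metric structures much less is known. Morley's theorem was proved by Ben Yaacov [B] and by Shelah and Usvyatsov [SU], and Hanson obtained a partial Baldwin--Lachlan theorem [Ha]. We know of no main gap theorem in this setting, even for $\omega$-stable theories. Atomless probability algebras already show two obstacles. They have no regular types. Moreover, a type supported on an event is orthogonal to the types supported on its complement, so orthogonality classes keep splitting as parameters are added. Thus dimensions attached to one node of a tree may depend on parameters from other branches.

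We prove here the main gap for the $(2^{|T|})^+$-saturated models of every stable theory in continuous logic, in a language of any cardinality (Theorem \ref{main}). Our proof needs this degree of saturation. It says nothing about models that are only $|T|^+$-saturated, and in particular it does not answer the question on $\aleph_1$-saturated models in [Sh2, Question 4.1].

One step of our proof resembles the proof of Shami's dichotomy between essential 1-basedness and supersimplicity for an arbitrary language [S]. There, a tuple is enlarged by realizations of a fixed type for as long as independence allows, which leaves the rest dominated. A canonical base is then computed from a Morley sequence whose parameter part stays independent. Our step has a similar form, with an arbitrary family of types in place of the type of $SU$-rank 1 (Proposition \ref{key}). It shows that orthogonality classes form a Boolean algebra, which replaces the regular types. A model partitions this algebra according to dimensions. If there are few models, we can remove the dependence of the partition on other branches (Propositions \ref{move} and \ref{overlap}), and the decomposition follows.

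We assume familiarity with forking in stable theories; see [Sh1, P], and [BBHU, BU] for continuous logic. Throughout, $T$ is a complete stable theory in continuous logic with a non-compact model, $|T|\geq\aleph_0$ is the cardinality of its language, and we work in a monster model $\CC=\CC^{eq}$. A classical theory is given the discrete metric.

\section{The dichotomy}

Let $\mu=2^{|T|}$. A set is \emph{short} if it has cardinality at most $|T|$, and \emph{small} if it has cardinality at most $\mu$. \textbf{A model always means a $|T|^+$-saturated model.}

Let $\kappa>|T|$ be regular. Recall that $\stp(c/A)$ is $\kappa$-isolated if it is implied by $\stp(c/A_0)$ for some $A_0\subseteq A$ of size less than $\kappa$. A model is \emph{$\kappa$-prime} over $A$ if it is $\kappa$-saturated and is obtained from $A$ by successively realizing $\kappa$-isolated types. \emph{Prime} means $|T|^+$-prime. A model is \emph{minimal} over $A$ if no smaller model contains $A$.

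\begin{definition}\em
Let $\nu$ be a cardinal and let $A$ be a subset of a model $N$. We define, by induction on the ordinal $\xi$, when $N$ has \emph{$\nu$-rank at most $\xi$ over $A$}. This holds if there are a model $M$ with $A\subseteq M\subseteq N$ and $|M|\leq\nu$, and an $M$-independent family of models $M\subsetneq N_i\subseteq N$, each of $\nu$-rank less than $\xi$ over $M$, such that $N$ is prime and minimal over $M\cup\bigcup_iN_i$.
\end{definition}

\begin{theorem}\label{main}
Let $T$ be any stable theory in continuous logic and let $\mu=2^{|T|}$. Then at least one of the following holds.

\noindent 1) For every $\kappa$ and every sufficiently large $\lambda$ with $\lambda^\mu=\lambda$, there are $2^\lambda$ non-isomorphic $\kappa$-saturated models of $T$ of density character $\lambda$.

\noindent 2) There is an ordinal $\gamma<\mu^+$ such that, for every $\alpha$ and for $\nu=(|\alpha|+2)^\mu$, every $\mu^+$-saturated model of $T$ of density character at most $\aleph_\alpha$ has $\nu$-rank at most $\gamma$ over $\emptyset$. Up to isomorphism there are at most $\beth_{\gamma+1}(\nu)$ such models.
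\end{theorem}

The rest of this section contains the tools that work in every stable theory. In Section 3 we draw consequences from the failure of 1), and in Section 4 we deduce 2) from them.

From now on a \emph{type} is a stationary type in any number of variables, identified with its non-forking extensions. It is \emph{finitary} if it has finitely many variables. A set $A$ is a \emph{base} of $p$, and $p$ is \emph{over} $A$, if $p$ does not fork over $A$ and $p|A$ is stationary. We write $p\perp A$ if $p$ is orthogonal to all strong types over $A$. We write $A\dom_BC$ if $y\ind_BA$ implies $y\ind_BC$ for all $y$. When we say that a model $H$ is \emph{dominated by $A$ over $M$}, we also require $MA\subseteq H$.

The next two facts are standard ([Sh1, Chapters IV and V], [P, Chapter 1]). Their proofs use only the calculus of independence, stationarity and saturation, so they apply without change to metric structures.

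\begin{fact}\label{orth}
1) Two types over a model $M$ are orthogonal iff any realizations of their restrictions to $M$ are independent over $M$.

\noindent 2) If $p\perp\stp(a_i/A\cup\{a_j\mid j<i\})$ for all $i$, then $p\perp\stp((a_i)_i/A)$.

\noindent 3) A type in $\rho$ variables is non-orthogonal to at most $\rho+|T|$ members of a family of pairwise orthogonal types.

\noindent 4) Let $C$ be a base of $p$. If $p\perp B$ and $D\ind_BC$, then $p\perp BD$. If $p\not\perp B$, and $\sigma$ is an automorphism over $\acl(B)$ with $\sigma C\ind_BC$, then $p\not\perp\sigma p$.

\noindent 5) If $D\ind_BAC$, then $A\dom_BC$ iff $A\dom_{BD}C$. If $A\dom_MC$, every type orthogonal to $\tp(A/M)$ is orthogonal to $\tp(C/M)$. For models $M\subseteq H\subseteq H'$ we have $H\dom_MH'$ iff $\tp(H'/H)\perp M$.
\end{fact}

\begin{fact}\label{prime}
1) There is a $\kappa$-prime model $P$ over any set $A$, and $P$ embeds over $A$ in every $\kappa$-saturated model containing $A$.

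\noindent 2) A prime model over $MA$, where $M$ is a model, is dominated by $A$ over $M$.

\noindent 3) If $P$ is $\kappa$-prime over $A$, and $A$ contains a base of a finitary type $p$ and a Morley sequence in $p$ of length $\kappa$, then $p^{(n)}|A\vdash p^{(n)}|P$ for all $n$.

\noindent 4) If $P$ is prime over $A$ and $Z\subseteq P$, there are $Z\subseteq Z'\subseteq P$ and $A'\subseteq A$, both of size at most $|Z|+|T|$, such that $P$ is prime over $AZ'$, and $Z'$ lies in a prime model over any set between $A'$ and $A$.
\end{fact}

\begin{definition}\em
For a class $\Sigma$ of types, $\Sigma^\perp$ is the class of types orthogonal to all members of $\Sigma$. An \emph{ideal} is a class of the form $\Sigma^\perp$. The ideals form a complete lattice under inclusion, written $\leq$, whose least element $0$ consists of the algebraic types. We identify a type $p$ with the ideal $p^{\perp\perp}$, and put $x\setminus z=x\wedge z^\perp$. We let $[A]$ be the join of all strong types over $A$. An ideal is \emph{generated over} a model $M$ if it is a join of types over $M$.
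\end{definition}

Every ideal is a join of finitary types. The following resembles an argument of [S]. For classical theories, variants of part 1) belong to the folklore of domination.

\begin{proposition}\label{key}
1) Let $A\subseteq C$ and let $p=\tp(a/A)$ be stationary. If $\stp(a/C)\perp p$, then $C\dom_Aa$.

\noindent 2) Let $\Sigma$ be a set of finitary types over a model $M$, and let $a$ be a tuple. There are an $M$-independent set $J$ of at most $|a|+|T|$ realizations of types in $\Sigma$, and a model $M^*$ dominated by $J$ over $M$, such that $\tp(a/M^*)\in\Sigma^\perp$. If $\tp(a/M^*)\perp\tp(a/M)$, then $J\dom_Ma$. In particular this holds if $\tp(a/M)\leq\bigvee\Sigma$.
\end{proposition}

\proof 1) Let $y\ind_AC$, and let $(a_nC_n\mid n\leq\omega)$ be a Morley sequence in $\stp(aC/Ay)$. Then $C_n\ind_Aya_{<n}$. If $a_{<n}$ is independent over $A$, it is therefore a Morley sequence in $p|C_n$. Orthogonality gives $a_{<n}\ind_{C_n}a_n$, and so $a_{<n}\ind_Aa_n$. By induction, the $a_n$ are independent over $A$. Since $\Cb(a/Ay)$ is definable over $a_{<\omega}$, it is independent from $a_\omega$ over $A$. Hence $a\ind_Ay$.

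2) Start from $M_0=M$. If $\tp(a/M_i)\not\perp t$ for some $t\in\Sigma$, choose $y_i\models t|M_i$ that forks with $a$ over $M_i$, and let $M_{i+1}$ be prime over $M_iy_i$. At limits take prime models over unions. By induction, $M_i$ is dominated by $y_{<i}$ over $M$. By local character the process stops after fewer than $(|a|+|T|)^+$ steps. The last assertions follow from 1).\qed

For classical theories, a result like part 1) below is due to Hernandez [He].

\begin{proposition}\label{boole}
1) If $p\not\perp q$, then $p\wedge q\neq0$. Hence the ideals form a complete Boolean algebra.

\noindent 2) If an ideal $x$ is invariant over a short subset of a model $M$, then $x\wedge[M]$ is generated over $M$. If $x$ and $z$ are generated over $M$, then so are $z\wedge x$ and $z\setminus x$.

\noindent 3) For models $P\subseteq P'\subseteq N$ we have $\tp(N/P')\wedge[P]\leq\tp(N/P)$.
\end{proposition}

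\proof 1) We may take $p,q$ finitary and over a model $M$. Let $\Sigma_1$ and $\Sigma_2$ be the sets of finitary types over $M$ orthogonal to $p$ and to $q$ respectively. Apply Proposition \ref{key}(2) to $\Sigma_1\cup\Sigma_2$ and $a\models p|M$. Write $J=J_1\cup J_2$ accordingly, and let $r_0=\tp(a/M^*)$. Choose $b\models q|M$ that forks with $a$ over $M$, with $b\ind_{Ma}J_1$. Since $a\ind_MJ_1$, we get $b\ind_MJ_1$, and then $b\ind_MJ$. So $J$ does not dominate $a$, and therefore $r_0\not\perp p$.

Let $C\subseteq M^*$ be a short base of $r_0$, and let $B\subseteq M$ be a short common base of $p$, $q$ and $\tp(C/M)$. Call $\sigma r_0$ \emph{generic for} a set $F$ if $\sigma$ fixes $\acl(B)$ and $\sigma C\ind_BF$. If $F$ is short, the pair $(\sigma C,F)$ is then conjugate over $B$ to a pair $(C,F_0)$ with $F_0\subseteq M$. Hence $\sigma r_0$ is orthogonal to every type over $F$ in $p^\perp\cup q^\perp$.

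Now continue the chain from $M^*$ as in the proof of Proposition \ref{key}(2), allowing at each stage any finitary type in $p^\perp\cup q^\perp$ over the current model. We reach a model $M'$ such that $r=\tp(a/M')$ is orthogonal to all these types. By saturation of $M'$, it is orthogonal to all of $p^\perp\cup q^\perp$, that is, $r\leq p\wedge q$. If $\sigma r_0$ is generic for $M'$, it is orthogonal to $\tp(M'/M^*)$ by Fact \ref{orth}(2,5), and not to $r_0$ by Fact \ref{orth}(4). So $a\notin M'$ and $r\neq0$.

Thus $x^\perp$ is the pseudocomplement of $x$. As $x^{\perp\perp}=x$, the lattice is Boolean.

2) Let $q$ be finitary over $M$, and let $B\subseteq M$ be a short base of $q$ over which $x$ is invariant. Suppose $x\wedge q$ is not generated over $M$. Then some non-algebraic finitary $r\leq x\wedge q$ is orthogonal to all types over $M$ below $x\wedge q$. Let $C$ be a short base of $r$. The model $M$ contains a Morley sequence of length $|T|^+$ in $\stp(C/B)$, and one of its terms is independent from $C$ over $B$. The corresponding conjugate of $r$ is orthogonal to $r$. So $r\perp B$, contradicting $r\leq q$.

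If $x$ is generated over $M$, then by Fact \ref{orth}(3) we have $q\wedge x=q\wedge x_0$, where $x_0$ is a join of at most $|T|$ finitary types over $M$. So the first assertion applies to $q\wedge x$ and $q\setminus x$.

3) By 2), $[P]\setminus\tp(N/P)$ is a join of types $t$ over $P$. For these $t|P\vdash t|N$, so $t\perp\tp(N/P')$.\qed

\begin{definition}\em
Let $N$ be a $\mu^+$-saturated model. For a model $P\subseteq N$ put $s(P)=\tp(N/P)$.

\noindent 1) A \emph{small extension} of $X\subseteq N$ is a submodel of $N$ that is prime over the union of $X$ and a small set.

\noindent 2) A finitary type $t$ over $P$ is \emph{abundant over $P$} if $N$ contains a Morley sequence of length $\mu^+$ in $t|P$. We call $P$ \emph{full on} an ideal $x$ if $s(P)\wedge x$ is below the join of the types abundant over $P$, and \emph{full} if this holds for $x=1$.

\noindent 3) Let $t$ be a non-algebraic finitary type over $N$. A set $X\subseteq N$ \emph{exhausts} $t$ if it is a base of $t$ and $t|X\vdash t|N$. Let $w(t)$ be the least size of such a set. We call $t$ \emph{homogeneous} if $w(t')=w(t)$ for all non-algebraic finitary $t'\leq t$ over $N$. Let $\bd_\rho(N)$ be the join of the homogeneous types $t$ with $w(t)=\rho$.
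\end{definition}

Note that $w(t)$ lies between $\mu^+$ and the density character of $N$. If $t$ is over a model $P\subseteq N$, then $P$ exhausts $t$ iff $t\perp s(P)$.

\begin{proposition}\label{realize}
Let $N$ be $\mu^+$-saturated.

\noindent 1) Let $X\subseteq N$ and let $b$ be a small tuple such that $p=\tp(b/X)$ has a small base in $X$. Assume $p\leq s(P)$ for every small extension $P$ of $X$. Then for every small $B\subseteq N$ there is $b'$ in $N$ with $b'\equiv_Xb$ and $b'\equiv_Bb$. The assumption holds if $X$ is a model and $p$ is below a join of types abundant over $X$.

\noindent 2) Let $P'$ be a small extension of a model $P$. If $t$ is a finitary type over $P'$ and $t\perp P$, then any Morley sequence in $t$ is a Morley sequence over $P'$ after deleting at most $\mu$ terms. If $P$ is full, so is $P'$.
\end{proposition}

\proof 1) Start with $Z=B$ and $q=\tp(b/XZ)$. Let $P\subseteq N$ be prime over $XZ$, and let $q'$ be a non-forking extension of $q$ to $P$. If $q'\not\perp p$, then $q'\not\perp s(P)$, so $q'$ has a forking extension to $N$. We may then enlarge $Z$ to another small set and replace $q$ by a forking extension. After fewer than $\mu^+$ steps we have $q'\perp p$.

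Choose a small model $Z_1\subseteq P$ that contains $Z$ and is a base of $q'$, such that $Z_0=Z_1\cap X$ is a base of $p$ and $Z_1\ind_{Z_0}X$. Let $b'$ realize $q'|Z_1$ in $N$. By Proposition \ref{key}(1), $b'\ind_{Z_0}X$, as required. For the last sentence, a type abundant over a model remains abundant over its small extensions.

2) By Fact \ref{prime}(4), $P'$ is prime over $PZ$ for a small $Z$ that contains a base of $t$ and a Morley sequence in $t$ of length $|T|^+$, with $Z\ind_{Z\cap P}P$. Then $t^{(n)}|Z\vdash t^{(n)}|PZ\vdash t^{(n)}|P'$, which gives the first assertion. So $[P']\setminus[P]$ is a join of abundant types. Finally, $s(P')\leq s(P)\vee([P']\setminus[P])$ by Proposition \ref{boole}(3).\qed

\begin{proposition}\label{dim}
Let $N$ be $\mu^+$-saturated. All types below are non-algebraic, finitary and over $N$.

\noindent 1) If $t\leq\bigvee_{i<|T|}t_i$, then $w(t)\leq\sup_iw(t_i)$.

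\noindent 2) A homogeneous type $t$ has a Morley sequence of length $w(t)$ in $N$.

\noindent 3) If $t'$ has a Morley sequence in $N$ of size greater than $w(t)$, then $t'\perp t$.

\noindent 4) The ideals $\bd_\rho(N)$ partition $[N]$, and every $t\leq\bd_\rho(N)$ is homogeneous with $w(t)=\rho$.
\end{proposition}

\proof 1) Let $X\subseteq N$ consist of sets of least size exhausting the $t_i$, a short base of $t$, and a Morley sequence in $t$ of length $|T|^+$. If $P\subseteq N$ is prime over $X$, then $t\perp s(P)$ and $t|X\vdash t|P$. So $X$ exhausts $t$.

2) Let $X\subseteq N$ be a base of $t$ with $|X|<w(t)$, and let $P$ be a small extension of $X$. If $t\not\leq s(P)$, some $t'\leq t$ over $P$ is exhausted by $P$. By Fact \ref{prime}(3,4), $w(t')\leq|X|+\mu<w(t)$, a contradiction. So $t|X$ is realized in $N$, by Proposition \ref{realize}(1).

3) Let $X$ exhaust $t$, have size $w(t)$, and contain a small model $B$ that is a base of $t$ and $t'$. Some $c\in N$ realizes $t'|X$. If $t\not\perp t'$, take $y\models t|B$ that forks with $c$ over $B$, with $y\ind_{Bc}X$. Then $y$ realizes $t|X$ but not $t|N$, a contradiction.

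4) By 1), a type below $t$ with least value of $w$ is homogeneous, so the ideals cover $[N]$. They are disjoint by 2) and 3). If $t\leq\bd_\rho(N)$, then $w(t)\leq\rho$ by 1) and Fact \ref{orth}(3), and $w(t)\geq\rho$ by 2) and 3).\qed

\section{The non-structure side}

\textbf{In this section we assume that 1) of Theorem \ref{main} fails.} So we can fix a regular $\kappa>\mu^+$ for which there are arbitrarily large $\lambda=\lambda^\mu$ with fewer than $2^\lambda$ $\kappa$-saturated models of density character $\lambda$. Call such a $\lambda$ \emph{sparse}. We use Shelah's devices of coding stationary sets and well-founded trees [Sh1], applied to partitions of the algebra of ideals.

\begin{definition}\em
A \emph{coloring} is a family $\be=(\be_\ell)$ of pairwise orthogonal ideals, indexed by a set of colors. Its \emph{support} is $\supp\be=\bigvee_\ell\be_\ell$. Lattice operations, invariance and generation over a model are understood color by color. Two colorings $\be,\bff$ \emph{agree on} $x$ if $\be\wedge x=\bff\wedge x$.

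We call $\be$ \emph{$\chi$-codable on} a set $A$ if $[A]\not\leq\supp\be$, and each $\be_\ell$ is a join of pairwise orthogonal finitary types $p$, each having a base $A_p\subseteq A$ with $|A_p|\leq\chi$ and $p\perp\stp(A/A_p)$.
\end{definition}

\begin{proposition}\label{code}
Let $M$ be a small model, $\chi\geq\kappa$, and $\lambda>\chi$ sparse. Fix a set of colors that is no larger than the set of cardinals strictly between $\chi$ and $\lambda$. In any list of $2^\lambda$ colorings, each $\chi$-codable on a set of size at most $\lambda$ containing $M$, two are conjugate over $M$.
\end{proposition}

\proof Assign distinct cardinals $\chi<\rho_\ell<\lambda$ to the colors. Given $\be$ and $A$, let $J$ be an $A$-independent set consisting of a Morley sequence $J_p$ of length $\rho_\ell$ for each of the given types $p\leq\be_\ell$. Let $N_0$ be $\kappa$-prime over $AJ$. For $j<\kappa$, let $N_{j+1}$ be $\kappa$-prime over $N_j$ together with an independent set containing $\lambda$ realizations of each finitary type over $N_j$ orthogonal to $\supp\be$. At limits take $\kappa$-prime models over unions. Since $\lambda^{|T|}=\lambda$, the union $N$ is $\kappa$-saturated of cardinality and density character $\lambda$.

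By orthogonality and Fact \ref{prime}(3), $A_pJ_p$ exhausts $p$ in $N$. So $p\leq\bd_{\rho_\ell}(N)$, by Proposition \ref{dim}. The ideal $[N]\setminus\supp\be$ is a join of types with Morley sequences of length $\lambda$ in $N$. Hence $\bd_{\rho_\ell}(N)=\be_\ell$. As $\lambda^\mu=\lambda$, two of the models $N$ are isomorphic over $M$.\qed

\begin{fact}\label{ladders}{\em [Sh3, \S1]}
Let $\theta$ and $\lambda$ be regular, with $\theta^+<\lambda$. There are a stationary set $S^*\subseteq\lambda$ of ordinals of cofinality $\theta$ and increasing cofinal maps $\eta_\delta:\theta\to\delta$ for $\delta\in S^*$, such that $\eta_\delta(\xi)=\eta_\beta(\zeta)$ implies $\xi=\zeta$ and $\eta_\delta|\xi=\eta_\beta|\xi$.
\end{fact}

Fix such data with $\theta\leq\mu^+$. A \emph{diagram of length $\lambda$} over a small model $M$ consists of the following.
\begin{itemize}
\item Small models $C_i\supseteq M$ for $i<\lambda$. The \emph{ladder} of $\delta\in S^*$ is $\bigcup_\xi C_{\eta_\delta(\xi)}$.
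\item For $\delta\in S^*$, a set $E_\delta$ of size at most $\mu^+$ that contains the ladder of $\delta$, and is independent over it from the union of all the $C_i$ and the other $E_\beta$.
\item Colorings $\be^\delta$ for $\delta\in S^*$, with a common set of at most $\mu^+$ colors. Their supports are orthogonal to each other and to $M$, and $\bigvee_\delta\be^\delta$ is $\mu^+$-codable on the union of all these sets.
\end{itemize}
For $S\subseteq S^*$ and $j\leq\lambda$ put $\be^S=\bigvee_{\delta\in S}\be^\delta$ and $A^S_j=\bigcup_{i<j}C_i\cup\bigcup_{\beta\in S\cap j}E_\beta$.

\begin{proposition}\label{compare}
Suppose a diagram over $M$ is given for every regular length greater than $\mu^{++}$. Then for one of them, of length $\lambda$ say, there are $S,S'\subseteq S^*$, an ordinal $\delta\in S\setminus S'$, and an automorphism $x\mapsto x'$ over $M$, such that $\be^S=(\be^{S'})'$, and $\delta$ is closed and a limit of closed ordinals. Here we write $A_j=A^S_j$ and $A'_j=(A^{S'}_j)'$, and call $j$ \emph{closed} if
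$$A_\lambda\ind_{A_j}A'_j\quad\mbox{and}\quad A'_\lambda\ind_{A'_j}A_j.$$
\end{proposition}

\proof For each regular $\lambda$ choose $2^\lambda$ subsets of $S^*$ whose pairwise differences are all stationary. Take a large sparse cardinal. If it is regular, Proposition \ref{code} gives distinct $S,S'$ with conjugate colorings.

If it is singular, write it as the supremum of an increasing sequence of regular $\lambda_k$. Place the diagrams of lengths $\lambda_k$ independently over $M$, with disjoint sets of colors. Apply Proposition \ref{code} to the $\prod_k2^{\lambda_k}$ choices of one set for each $k$, and take a $k$ at which the two conjugate choices differ.

In either case, the closed ordinals contain a club by local character.\qed

In the situation of Proposition \ref{compare} we write $R_j=A_j\cup A'_j$.

\begin{proposition}\label{chains}
If $(M_\xi\mid\xi<\theta)$ is an increasing chain of models and $P$ is prime over its union, then $[P]=\bigvee_\xi[M_\xi]$.
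\end{proposition}

\proof Otherwise some non-algebraic finitary $p$ over $P$ is orthogonal to every $M_\xi$. We may assume that $\theta\leq|T|$ is an infinite regular cardinal and, by Fact \ref{prime}(4), that all the models are small. Put $M=M_0$. Choose the $C_i$ to form an independent tree in which each $(C_{\eta_\delta(\xi)}\mid\xi<\theta)$ is a copy of the chain; if $i$ is on no ladder, put $C_i=M$. Let $(E_\delta,p_\delta)$ be a copy of $(P,p)$ over the ladder of $\delta$, placed independently. By domination and Fact \ref{orth}(4):

\smallskip
$(*)$ If $Y$ is independent from the ladder of $\delta$ over some $C_{\eta_\delta(\xi)}$, then $p_\delta\perp Y$.
\smallskip

\noindent This applies to each $C_i$ and to each $E_\beta$ with $\beta\neq\delta$. Add these sets to $E_\delta$ one by one, first the $C_i$ in increasing order. Each has a type that does not fork over a subset of itself. So by Fact \ref{orth}(2), the types $p_\delta$ give a diagram with one color.

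Apply Proposition \ref{compare}. Then $p_\delta\not\perp p'_\beta$ for some $\beta\in S'$, and $\beta\neq\delta$. Choose a closed $\delta_0<\delta$ such that either $\beta<\delta_0$, or $\beta>\delta$ and $\eta_\beta$ misses $[\delta_0,\delta)$. Then $E'_\beta\ind_{R_{\delta_0}}R_\delta$. The ladder of $\delta$ lies in $R_\delta$, and it is independent from $R_{\delta_0}$ over $C_{\eta_\delta(\xi)}$ once $\eta_\delta(\xi)\geq\delta_0$. So $(*)$ gives $p_\delta\perp E'_\beta$, a contradiction.\qed

\begin{proposition}\label{graph}
Let $M\subseteq B,C\subseteq E$ be small models with $B\ind_MC$. Let $\be$ be a coloring generated over $E$ whose support is orthogonal to $B$ and to $C$. Then there are a set $Y\supseteq B$ with $Y\ind_MC$, and two families $\Phi\ni\mathrm{id}$ and $\Psi$ of automorphisms over $M$, such that:

\noindent a) $\bigvee_{\sigma\in\Phi}\sigma\be=\bigvee_{\tau\in\Psi}\tau\be$;

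\noindent b) $\sigma E\ind_{\sigma C}\tau E$ whenever $\sigma,\tau$ are distinct members of the same family;

\noindent c) for every $\tau\in\Psi$, either $\tau E\subseteq Y$ or $B\ind_MC\cup\tau E$.
\end{proposition}

\proof At most $\mu$ colors of $\be$ are non-zero. Take $\theta=\mu^+$. Let the $C_i$ and the $B_\delta$ be an $M$-independent family of copies of $C$ and $B$. Let $(E_{\delta,\xi},\be^{\delta,\xi})$ be a copy of $(E,\be)$ over $B_\delta C_{\eta_\delta(\xi)}$, independent from everything else over this set. Put $E_\delta=\bigcup_\xi E_{\delta,\xi}$, and let $\be^\delta$ give the color $(\xi,\ell)$ to $\be^{\delta,\xi}_\ell$. Each of the other sets $C_i$, $B_\beta$, $E_{\beta,\zeta}$ is independent from $E_{\delta,\xi}$ over $B_\delta$ or over $C_{\eta_\delta(\xi)}$, so $\supp\be^{\delta,\xi}$ is orthogonal to it. As in the previous proof, we have a diagram.

Apply Proposition \ref{compare}, and note that $B_\delta\ind_MR_\delta$. By local character, and since $\delta$ has cofinality $\mu^+$, there are a small set $\Gamma\subseteq S'$ of ordinals above $\delta$ and a closed $\delta_0<\delta$, such that no $\eta_\beta$ with $\beta\in\Gamma$ meets $[\delta_0,\delta)$, and
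$$B_\delta\ind_GA'_\lambda R_\delta,\qquad\mbox{where}\quad G=R_{\delta_0}\cup\bigcup_{i\geq\delta}C'_i\cup\bigcup_{\beta\in\Gamma}E'_\beta.$$
Let $Y_1$ be the union of $G$ and all $E'_{\beta,\zeta}$ with $\delta<\beta\in S'$ and $\eta_\beta(\zeta)\notin[\delta_0,\delta)$. Put $Y=Y_1B_\delta$. Then $Y_1\ind_{R_{\delta_0}}R_\delta$ and $B_\delta\ind_{Y_1}R_\delta$, so $Y\ind_{R_{\delta_0}}R_\delta$. Fix $\xi$ with $\eta_\delta(\xi)\geq\delta_0$. Since $C_{\eta_\delta(\xi)}\ind_MR_{\delta_0}$, we get $C_{\eta_\delta(\xi)}\ind_MY$.

Suppose $\beta\in S'$ and $E'_{\beta,\xi}\not\subseteq Y$. Then either $\beta<\delta$, or $\beta\notin\Gamma$ and $\eta_\beta(\xi)<\delta<\beta$. In both cases $E'_{\beta,\xi}\ind_{R_\delta}G$. Hence $E'_{\beta,\xi}\ind_{R_\delta}B_\delta$, and so $B_\delta\ind_MR_\delta E'_{\beta,\xi}$.

After an automorphism over $M$, we may identify $E_{\delta,\xi}$ with $E$. Let $\Phi$ consist of maps taking $E$ to the $E_{\beta,\xi}$ for $\beta\in S$, and $\Psi$ of maps taking $E$ to the $E'_{\beta,\xi}$ for $\beta\in S'$. Then a) is the equality of the colors $(\xi,\ell)$, b) holds by construction, and c) was just shown.\qed

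\begin{corollary}\label{ndop}
If $M\subseteq B,C$ are models, $B\ind_MC$, and $E$ is prime over $BC$, then $[E]=[B]\vee[C]$.
\end{corollary}

\proof Otherwise some non-algebraic finitary $p$ over $E$ is orthogonal to $B$ and $C$. By Fact \ref{prime}(4) we may take the models small. Apply Proposition \ref{graph} to the single color $p$. By c) and domination, each $\tau E$ with $\tau\in\Psi$ is independent from $E$ over $B$ or over $C$. So $p\perp\tau p$ for all $\tau\in\Psi$, contradicting a).\qed

We now describe the part of the algebra that will lie above a given node of a tree.

\begin{definition}\em
For a model $M$ and a set $A$, let $V_M(A)$ be the largest ideal orthogonal to $[ML]$ for every $L\ind_MA$. For an ideal $x$, let $\nabla x$ be the join of all $V_P(b)$, where $P$ is a model and $\tp(b/P)\leq x$.
\end{definition}

Clearly $A\dom_MA'$ implies $V_M(A')\leq V_M(A)$.

\begin{proposition}\label{V}
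1) $V_M(A)$ is the join of the ideals $[H]\setminus[M]$, where $H$ is a model dominated by $A$ over $M$.

\noindent 2) If $M\subseteq M'$ are models and $A\ind_MM'$, then $V_{M'}(A)=V_M(A)$.

\noindent 3) If $(A_i)$ is independent over $M$, the ideals $V_M(A_i)$ partition $V_M(\bigcup_iA_i)$.

\noindent 4) If $M\subseteq Y$ and $C\ind_YC'$, then $[C]\wedge V_M(YC')\leq V_M(Y)$.

\noindent 5) $\nabla$ preserves joins, and $\nabla V_M(A)\leq V_M(A)$.
\end{proposition}

\proof We first show that every set splits.

\begin{subclaim}
Let $(A_i)$ be independent over $M$, let $L_0\supseteq M$ be a model independent from $\bigcup_iA_i$ over $M$, and let $C$ be any set. There are models $H_i$ dominated by $A_i$ over $M$, and a model $L\supseteq L_0$ independent from $\bigcup_iA_i$ over $M$, such that $[C]\leq[L]\vee\bigvee_i[H_i]$.
\end{subclaim}

\proof We enlarge such $H_i$ and $L$ together with a model $W$ containing them, keeping $[W]=[L]\vee\bigvee_i[H_i]$. To start, take $L=L_0$ and $H_i$ prime over $MA_i$, and adjoin them one at a time using Corollary \ref{ndop} and Proposition \ref{chains}.

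Suppose $C\not\subseteq W$. Then $\tp(C/W)$ is non-orthogonal to a finitary type $t$ that is either over $L$, or over some $H_i$ and orthogonal to $M$. Let $K$ be the model in question, and let $y\models t|W$ fork with $C$ over $W$. Replace $K$ by a prime model $K'$ over $Ky$, and $W$ by a prime model over $WK'$. The equation persists by Corollary \ref{ndop}. At limits take a prime model over the union of the models $W$, and inside it prime models over the other unions; Proposition \ref{chains} applies. By local character we reach $C\subseteq W$.\qed

1) Each such $[H]\setminus[M]$ is below $V_M(A)$, by Proposition \ref{boole}(2) and Fact \ref{orth}(4). Conversely, split a base of a type $r\leq V_M(A)$. As $r\perp L$, we get $r\leq[H]\setminus[M]$.

2) The inequality $\geq$ is clear. For $\leq$, argue as in 1) with $L_0=M'$.

3) The ideals are disjoint by 1), and they cover by the Subclaim.

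4) By the Subclaim and 1), $[C]\leq V_M(Y)\vee[L]$ for some $L\ind_MY$. Moving $L$ over $CY$, we may assume $L\ind_{CY}C'$. Then $L\ind_MYC'$, so $[L]\perp V_M(YC')$.

5) Let $\tp(b/P)\leq\bigvee_ix_i$. By 2) we may enlarge $P$ so that $\tp(b/P)$ is below a join of finitary types over $P$, each below some $x_i$. Proposition \ref{key}(2) and 3) give $V_P(b)\leq\bigvee_i\nabla x_i$. The same argument, together with 1) and 2), reduces the second assertion to showing that $V_H(b)\leq V_M(A)$ when $H$ is dominated by $A$ over $M$ and $\tp(b/H)\perp M$. This holds because a model dominated by $b$ over $H$ is then dominated by $A$ over $M$.\qed

The next two propositions control the dependence of a coloring on other branches. The first removes such a dependence. The second replaces a piece of a coloring by a compatible copy that is independent from a given set.

\begin{proposition}\label{move}
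In the situation of Proposition \ref{graph}, assume also that $B\dom_CE$. Then $\be$ is invariant over a set $Y\supseteq B$ with $Y\ind_MC$.
\end{proposition}

\proof We have $\supp\be\leq[E]\setminus[C]\leq V_C(B)=V_M(B)$. If $B\ind_M\sigma E$, then $\sigma(\supp\be)\perp V_M(B)$. So a), b) and c) give
$$\be=V_M(B)\wedge\bigvee\{\tau\be\mid\tau\in\Psi,\ \tau E\subseteq Y\},$$
which is invariant over $Y$.\qed

\begin{proposition}\label{overlap}
Let $M\subseteq W$ be small models, let $\be$ be a coloring generated over $W$, and let $D\supseteq M$ be a small set. Let $0\neq u\leq\supp\be$ be orthogonal to $M$ and to $V_M(D)$. Then there is an automorphism $\varphi$ over $M$ such that $\varphi(WD)\ind_MD$, $WD\ind_M\varphi D$, $u\not\perp\varphi(\supp\be)$, and
$$\be\wedge V_M(\varphi W)\leq\varphi\be,\qquad\varphi\be\wedge V_M(W)\leq\be.$$
\end{proposition}

\proof Write $V$ for $V_M$. Since $u\perp V(D)$, we may shrink $u$ to a finitary type below $[MA]$, for some short $A\ind_MD$. Then $u\leq V(A)$. Enlarge $D$, keeping it independent from $A$ over $M$, for as long as this causes forking with the union of $A$, $W$ and a short base of $u$. We obtain small models $L\supseteq D$ and $F\supseteq LAW$ such that $L\ind_MA$, $A\dom_LF$, and $u$ is over $F$. Put $\bff=\be\setminus[L]$. It is generated over $F$, and $u\leq\supp\bff\leq V(A)$.

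Take two conjugates $(L_i,F_i,\bff^i,u_i)$, $i=1,2$, of this configuration over $\acl(MA)$, independent over $MA$. Then $A,L_1,L_2$ are independent over $M$, and $u_1\wedge u_2\neq0$ by Fact \ref{orth}(4). Let $E\supseteq F_1F_2$ be a small model. Let $\bg$ be the coloring of $\supp\bff^1\vee\supp\bff^2$ that records both colors, with a blank where one of them is undefined. Apply Proposition \ref{graph} to $\bg$, with $B=L_1$ and $C=L_2$.

By b), $\sigma A\ind_M\tau E$ for distinct members $\sigma,\tau$ of the same family, so $\sigma(\supp\bg)\perp V(\tau E)$. Hence the coloring in a) agrees with $\bg$ on $V(A)$, and with $\tau\bg$ on $V(\tau E)$ for $\tau\in\Psi$. Choose $\tau\in\Psi$ such that $\tau(\supp\bg)$ meets $u_1\wedge u_2$. By c), $L_i\ind_M\tau E$ for some $i$. Conjugate the $i$-th configuration back to the original one. The images of $\tau E$ and $\tau\bff^i$ are a model $K$ and a $K$-invariant coloring $\bff'$ such that
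$$L\ind_MK,\qquad u\not\perp K,\qquad\bff\mbox{ and }\bff'\mbox{ agree on }V(A)\wedge V(K).$$

Let $\varphi$ be an automorphism over $K$ with $\varphi F\ind_KF$. Then $\varphi F\ind_ML$, $F\ind_M\varphi L$ and $u\not\perp\varphi u$. Consider $x=\be_\ell\wedge V(\varphi F)$. It is orthogonal to $L$, so $x\leq\bff_\ell\leq V(A)$. By Proposition \ref{V}(4), $x\leq V(K)$, so $x\leq\bff'_\ell$. Since $V(\varphi F)=V(\varphi A)\vee V(\varphi L)$ and $[F]\perp V(\varphi L)$, also $x\leq V(\varphi A)$. As $\varphi\bff$ and $\bff'$ agree on $V(\varphi A)\wedge V(K)$, we get $x\leq\varphi\be_\ell$. This gives the first inequality. The same argument for $\varphi^{-1}$ gives the second.\qed

Let $\Delta_0=0$, let $\Delta_{\xi+1}$ be the largest ideal $x$ with $\nabla x\leq\Delta_\xi$, and take joins at limits. These ideals are invariant and increasing. There are at most $\mu$ conjugacy classes of finitary types, so $\Delta_\gamma=\Delta_{\gamma+1}$ for some $\gamma<\mu^+$. We fix this $\gamma$.

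\begin{proposition}\label{shallow}
$\Delta_\gamma=1$.
\end{proposition}

\proof Suppose $\Omega=\Delta_\gamma^\perp\neq0$. If $0\neq\tp(b/P)\leq\Omega$, then $V_P(b)$ meets $\Omega$; otherwise $\tp(b/P)\leq\Delta_{\gamma+1}$. We construct an increasing sequence of models $M_n$, and non-zero ideals $x_n\leq\Omega$ generated over $M_n$, such that $\tp(M_{n+1}/M_n)\leq x_n$, $x_{n+1}\perp M_n$, and:

\smallskip
$(*)$ If a non-algebraic finitary $z\leq x_n$ has a short base independent from $M_{n+1}$ over $M_n$, then $\nabla z$ meets $x_{n+1}$.
\smallskip

\noindent Take $M_0$ small and $x_0=\Omega\wedge[M_0]\neq0$. Given $z\leq x_n$ with a short base, let $P$ be a model containing $M_n$ and this base, and let $b\models z|P$. By Proposition \ref{key}(2), $V_P(b)\leq V_{M_n}(J)$ for some $J\ind_{M_n}P$ with $\tp(J/M_n)\leq x_n$. So there is a model $H$ dominated by $J$ over $M_n$ such that $[H]\setminus[M_n]$ meets $\nabla z\wedge\Omega$. Take one such $H$ for each conjugacy class over $M_n$ of types $z$ with a short base, and place these models independently over $M_n$. Let $M_{n+1}$ be prime over them, and let $x_{n+1}=(\Omega\wedge[M_{n+1}])\setminus[M_n]$.

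Let $\chi=\kappa+\sup_n|M_n|$ and let $\lambda$ be a large sparse cardinal. To each of the $2^\lambda$ sets $h$ of hereditary cardinality at most $\lambda$ we attach a tree whose nodes of even level carry sets. The root carries $h$. A node carrying $k$ has $\chi$ children, and each of these has $\lambda$ children carrying $k_1$, for every $k_1\in k$. Form an independent tree of copies $(M_\eta,x_\eta)$ of the $(M_n,x_n)$, with $M_0$ at the root. The $x_\eta$ are pairwise orthogonal by Fact \ref{orth}(4). Color $x_\eta$ by the level of $\eta$ when this level is even. This coloring is $\chi$-codable. Indeed, over the models of $\eta$ and its children, the remaining models can be added one by one with types below ideals $x_\zeta$ with $\zeta\neq\eta$.

By Proposition \ref{code}, two sets $h\neq h'$ have the same coloring, after moving the second tree over $M_0$. We show that if $\eta,\eta'$ are nodes of the two trees of the same even level and $x_\eta$ meets $x'_{\eta'}$, then they carry the same set. For the roots this is a contradiction. We use $\in$-induction on the set $k$ carried by $\eta$.

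Take a non-algebraic finitary $z\leq x_\eta\wedge x'_{\eta'}$, and let $k_1\in k$. Almost all children of $\eta$ are independent over $M_\eta$ from a short base of $z$. Applying $(*)$ twice in this way, we find a grandchild $\zeta$ of $\eta$ carrying $k_1$, and a non-zero $z_2\leq x_\zeta\wedge\nabla\nabla z$. Then $z_2$ meets $x'_{\zeta'}$ for some $\zeta'$ of the same level as $\zeta$.

The node $\zeta'$ lies above $\eta'$. This is clear if $\eta'$ is the root. Otherwise let $M^-$ be the model at the parent of $\eta'$. Then $z_2\leq V_{M^-}(M'_{\eta'})$ by Proposition \ref{V}(5), and this ideal is orthogonal to the model of any node that is not at or above $\eta'$. By induction, $\zeta'$ carries $k_1$. So $k$ is contained in the set carried by $\eta'$. The reverse inclusion is proved in the same way.\qed

\section{The structure side}

In this section we use only the conclusions of Corollary \ref{ndop} and Propositions \ref{chains}, \ref{V}, \ref{move}, \ref{overlap} and \ref{shallow}. Fix a $\mu^+$-saturated model $N$ of density character at most $\aleph_\alpha$. Let $\nu=(|\alpha|+2)^\mu$, and let $\bd$ be the coloring $(\bd_\rho(N))_\rho$.

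\begin{proposition}\label{closure}
Let $P,K\subseteq N$ be models with $P$ full, let $a\in N$ be a finite tuple, and let $Z\subseteq N$ be small. There are small models $L\subseteq W\subseteq N$ with $Za\subseteq W$ such that:

\noindent a) $\bd\wedge[W]$ is generated over $W$;

\noindent b) $W\cap P$ and $W\cap K$ are models, $W\ind_{W\cap P}P$ and $W\ind_{W\cap K}K$;

\noindent c) $W\cap P\subseteq L$, $a\ind_PL$ and $a\dom_LW$.
\end{proposition}

\proof We may assume $a\in Z$. We first show that any small $L_0\subseteq N$ with $a\ind_PL_0$ extends to a small $L_1\subseteq N$ with $a\ind_PL_1$ and $a\dom_{PL_1}Z$. By local character it suffices, when $a$ does not dominate $Z$ over $PL_0$, to enlarge $L_0$ so that $Z$ forks, keeping it independent from $a$.

Let $P'\subseteq N$ be prime over $PL_0$. It is full, and $a\ind_PP'$. If $Z$ forks with $P'$ over $PL_0$, add a finite part of $P'$. Otherwise some finite $y\ind_{P'}a$ forks with $Z$ over $P'$. Let $q=\tp(Z/P')$. By Proposition \ref{key}(2), $y$ is dominated over $P'$ by an independent set $J_1\cup J_2$ with $\tp(J_1/P')\leq q$ and $\tp(J_2/P')\perp q$. Choosing this set independent from $Z$ over $P'y$, we make it independent from $a$ over $P'$. It forks with $Z$, so $J_1$ does. Apply Proposition \ref{realize}(1) to $aJ_1$, with $X=P'$ and $B$ the union of $Z$ and a small base of $\tp(ZJ_1/P')$. This lets us take $J_1\subseteq N$. Add $J_1$ and that base to $L_0$.

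Now build increasing chains of small models $L_j\subseteq W_j\subseteq N$ for $j<|T|^+$, with $Z\subseteq W_0$ and $a\ind_PL_j$. Choose $L_{j+1}\supseteq W_j\cap P$ with $a\dom_{PL_{j+1}}W_j$. (To make it a model, enlarge it inside a prime model over its union with $P$.) Let $W_{j+1}$ contain small submodels of $P$ and $K$ that are bases of $\tp(W_j/P)$ and $\tp(W_j/K)$, and bases of enough types to generate $\bd\wedge[W_j]$. The unions are as required.\qed

Given a model $M\subseteq N$ and a finite tuple $a\in N$, put $Q(H)=[H]\setminus[M]$. Call a model $H\subseteq N$ \emph{admissible for $(M,a)$} if it is dominated by $a$ over $M$ and $\bd\wedge Q(H)$ is generated over $H$.

\begin{proposition}\label{hull}
Let $M\subseteq N$ be $\mu^+$-saturated and full. If some small extension $H_0$ of $M$ is admissible for $(M,a)$, then there is a $\mu^+$-saturated admissible $H$ with $s(H)\leq[M]$.
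\end{proposition}

\proof We enlarge $H_0$ by steps of the following kind.

\begin{subclaim}\label{step}
Let $H$ be admissible and full on $Q(H)$, and let $c\in N$ be a finite tuple with $\tp(c/H)\not\perp Q(H)$. Then some admissible small extension $H'$ of $H$ forks with $c$ over $H$.
\end{subclaim}

\proof Take a non-algebraic finitary $t\leq\tp(c/H)\wedge Q(H)$ over $H$. By Proposition \ref{realize}(1), some $y\models t|H$ in $N$ forks with $c$ over $H$. If $V_H(y)=0$, let $H'$ be prime over $Hy$; then $[H']=[H]$ and we are done.

Otherwise $0\neq V_H(y)\leq V_M(a)$, by Proposition \ref{V}(5). As $y$ is dominated over $H$ by a Morley sequence in $\tp(c/H)$, we get $V_H(c)\wedge V_M(a)\neq0$. This ideal is invariant over a small subset of $N$ by Proposition \ref{V}(2), so it contains a non-algebraic finitary type $z$ over $N$. It suffices to find an admissible small extension $H'$ with $z\leq[H']$.

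Apply Proposition \ref{closure} with $P=M$, $K=H$, and $Z$ a short base of $z$. Put $M_0=W\cap M$ and $B=W\cap H$. Since $a\dom_MH$, we have $B\ind_{M_0}L$. Let $F\subseteq W$ be prime over $BL$, so that $[F]=[B]\vee[L]$, and let $\be=\bd\wedge([W]\setminus[F])$. By Proposition \ref{move}, $\be$ is invariant over some $Y\supseteq B$ with $Y\ind_{M_0}L$. Then $Y\ind_BF$. Moving $Y$ over $W$, we may assume $Y\ind_WH$, and hence $Y\ind_BH$.

Choose $L'\subseteq M$ conjugate to $L$ over $M_0$, and so over $B$. Then $F$ has a $B$-conjugate $F'\subseteq H$. By stationarity, some automorphism $\sigma$ over $Y$ takes $F$ to $F'$. Put $W'=\sigma W$. We may arrange $W'\ind_{YF'}H$, so that $W'\ind_{F'}H$. Since $\sigma\be=\be$, the coloring $\be$ is generated over $W'$ and has support $[W']\setminus[F']$.

The type $p=\tp(W/F)$ is orthogonal to $L$, because $a\dom_LW$. So $p\leq[B]\setminus[M_0]$, and then $p\leq\tp(W/B)$ by Proposition \ref{boole}(3). Both bounds are fixed by $\sigma$. Hence $\tp(W'/H)=\sigma p\leq s(H)\wedge Q(H)$. By Proposition \ref{realize}(1) we may move $W'$ into $N$, keeping its types over $H$ and over $WF'$. This does not move $\be$.

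Let $H'\subseteq N$ be prime over $HW'$. It is dominated by $a$ over $M$, since $\sigma p\perp M$. Also $[H']=[H]\vee\supp\be$ by Corollary \ref{ndop}. So $H'$ is admissible, and $z\leq[W]\setminus[L]\leq[B]\vee\supp\be\leq[H']$.\qed

We build a chain of admissible models $H_j$, using Subclaim \ref{step} at successors and prime models over unions at limits. The latter are admissible by Proposition \ref{chains}. The steps must be ordered so that $H_j$ stays full on $Q(H_j)$.

For $j$ zero or a successor, write the new part of $Q(H_j)$ as a join of pairwise orthogonal homogeneous types over $H_j$; this is possible by admissibility. We say that these types are \emph{born} at $j$. For each such $t$, take a set of size $w(t)$ exhausting $t$, and list its finite tuples in order type $w(t)$. A tuple $c$ in this list is \emph{settled} once $\tp(c/H_k)\perp t$ for some $k\geq j$. If the whole list is settled, the current model exhausts $t$. A step from $H_k$ to $H_{k+1}$, with $k\geq j$, \emph{touches} $t$ if $\tp(H_{k+1}/H_k)\not\perp t$. Each step touches at most $\mu$ types.

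At its birth, $t$ has a Morley sequence of length $w(t)$ in $N$ over the current model, by Propositions \ref{dim}(2) and \ref{realize}(2). This sequence loses at most $\mu$ terms at a step that touches $t$. It loses none at other steps, nor at limits, by Fact \ref{prime}(3). So $t$ is abundant as long as it has been touched fewer than $w(t)$ times.

We group the steps into rounds of at most $\mu$ steps. A round begins with any application of Subclaim \ref{step}. For each $t$ touched during the round, we take the first tuple of its list that was not settled when the round began, and apply the Subclaim to it until it is settled. This takes at most $|T|$ steps. These steps may touch further types, so we repeat $\omega$ times.

At any moment, each type $t$ has either been touched in fewer than $w(t)$ rounds, and is abundant, or has its whole list settled. So the current model $H_k$ is always full on $Q(H_k)$. The chain is strictly increasing, so it ends with a model $H$ such that $s(H)\perp Q(H)$, that is, $s(H)\leq[M]$.

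It remains to realize in $H$ the type of a given $c\in N$ over a small $A\subseteq H$. By Proposition \ref{key}(2), $c$ is dominated over $H$ by a short $J\ind_MH$. Enlarge $A$ so that it contains a short base $B$ of $\tp(cJ/H)$, $A\cap M$ is a model and a base of $\tp(J/H)$, and $A\ind_{A\cap M}M$. Let $J'\subseteq M$ realize $\tp(J/A\cap M)$; then $J'\equiv_AJ$. Choose $c'\in H$ with $c'J'\equiv_BcJ$. Since $J'\dom_Bc'$, we get $c'\ind_BA$, and so $c'\equiv_Ac$.\qed

\begin{proposition}\label{root}
Let $A\subseteq N$ with $|A|\leq\nu$. There are a model $M$ with $A\subseteq M\subseteq N$ and $|M|\leq\nu$, an $M$-independent set of finite tuples $a_i\notin M$, and $\mu^+$-saturated models $N_i\subseteq N$ dominated by $a_i$ over $M$, such that $N$ is prime and minimal over $M\cup\bigcup_iN_i$. Moreover, if $\xi$ is least with $s(M)\leq\Delta_\xi$, then each $V_M(a_i)$ is below $\Delta_\zeta$ for some $\zeta<\xi$.
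\end{proposition}

\proof A \emph{pattern} over a small model $M_0\subseteq N$ is a tuple $\pi=(a,L,W,\be)$ of the following kind. The sets $M_0\subseteq L\subseteq W$ are small models. The tuple $a\in W$ is finite and not in $L$, with $a\ind_{M_0}L$ and $a\dom_LW$. The coloring $\be$ is generated over $W$, its support is $[W]\setminus[L]$, and its colors are infinite cardinals up to $\aleph_\alpha$. Note that $\supp\be\leq V_{M_0}(a)$. The pattern \emph{occurs} if $W\subseteq N$ and $\be\leq\bd$.

There are at most $\nu$ patterns up to conjugacy over $M_0$. For each class choose a small $B_\pi\subseteq N$ and a set $X_\pi\subseteq N$, with $|X_\pi|$ as small as possible, such that no occurring pattern $(a,L,W,\be)$ in the class satisfies both
$$L\ind_{M_0}B_\pi\quad\mbox{and}\quad a\ind_{M_0}LX_\pi.$$
This is possible, since a dense subset of $N$ would do as $X_\pi$. For each homogeneous $t$, choose a set $X_t$ of size $w(t)$ exhausting $t$.

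Given $M$, the \emph{distinguished sets} are the $X_\pi$ for patterns over small submodels of $M$, the $X_t$ for homogeneous $t$ over $M$, and one dense subset of $N$ of least size. Since $\nu^\mu=\nu$, a chain of length $\mu^+$ gives a $\mu^+$-saturated $M\supseteq A$ of size at most $\nu$ such that $\bd\wedge[M]$ is generated over $M$, and $M$ contains all these $B_\pi$ and all distinguished sets of size at most $\nu$. There are at most $\nu$ distinguished sets.

We choose the $a_i$ and $N_i$ one at a time, with $s(N_i)\leq[M]$. With them we build an increasing model $P\subseteq N$. We start from $M$, pass to a prime model over $PN_i$ at each step, and take prime models over unions at limits. Let $X$ be the union of $M$ and the $a_i$ chosen so far. Then $X\dom_MP$ and $[P]=[M]\vee\bigvee_i[N_i]$. By Proposition \ref{boole}(3), it follows that $s(P)\leq s(M)\leq[M]$.

Call a stage \emph{good} if there is $\rho\geq\nu$ such that $|X|\leq\rho$ and $P$ contains all distinguished sets of size at most $\rho$. At a good stage, a homogeneous $t$ over $M$ is exhausted by $P$ if $w(t)\leq\rho$, and is abundant over $P$ otherwise. So $P$ is full, and $s(P)$ is generated over $M$. By Proposition \ref{boole}(2), $s(P)$ is the join of the set $\Sigma$ of finitary types over $M$ that lie below $s(P)\wedge\Delta_{\zeta+1}$ for some $\zeta<\xi$. The initial stage is good, so $M$ is full.

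\begin{subclaim}\label{rootstep}
At a good stage, for every $c\in N\setminus P$ there is $a'\in N$ that realizes $t|P$ for some $t\in\Sigma$ and forks with $c$ over $P$, such that some small extension of $M$ is admissible for $(M,a')$.
\end{subclaim}

\proof If $V_P(c)=0$, then $\tp(c/P)\leq s(P)\wedge\Delta_1$, so it is non-orthogonal to some $t\in\Sigma$ below $\Delta_1$. Proposition \ref{realize}(1) gives $a'$, and a prime model $H$ over $Ma'$ has $Q(H)=0$.

Otherwise $V_P(c)$ contains a non-algebraic finitary type $z$ over $N$. By Propositions \ref{key}(2) and \ref{V}(3), $V_P(a)$ meets $z$ for some $a\models t|P$ with $t\in\Sigma$. By Propositions \ref{V}(2) and \ref{realize}(1) we may take $a\in N$. Apply Proposition \ref{closure} with $K=M$ and $Z$ a short base of $z$. We obtain an occurring pattern $\pi=(a,L,W,\be)$ over $M_0=W\cap M$, with $L\ind_{M_0}B_\pi$ and $a\ind_{M_0}LP$. Hence $X_\pi\not\subseteq P$, and so $|X_\pi|>\rho$. By the minimality of $|X_\pi|$:

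\smallskip
$(*)$ For every small $D\subseteq N$, some conjugate $\pi^*=(a^*,L^*,W^*,\be^*)$ of $\pi$ over $M_0$ occurs, with $L^*\ind_{M_0}D$ and $a^*\ind_{M_0}L^*DX$.
\smallskip

Write $V$ for $V_{M_0}$. Apply Proposition \ref{overlap} with $D=L$ and $u=z\wedge V(a)$. It gives a conjugate $\pi'=(a',L',W',\be')$ with $W'\ind_{M_0}L$, $W\ind_{M_0}L'$, $z\not\perp\supp\be'$ and $\be'\wedge V(W)\leq\be$. Moving $\pi'$ over $W$, we may assume that $L'\subseteq M$ and $W'\ind_{WL'}X$. Since $W\ind_LP$ and $a'\ind_{M_0}LL'$, we get $a'\ind_{M_0}X$.

We now cover the rest of $\supp\be'$ by occurring patterns. We maintain a small set $D\subseteq N$ and a $D$-invariant coloring $\bff\leq\bd$ such that
$$W'\ind_DX,\qquad a'\ind_{M_0}X,\qquad\be'\wedge V(D)\leq\bff.$$
Initially $D=WL'$ and $\bff=\be$. The last condition holds because $V(D)=V(W)\vee V(L')$ and $V(a')\perp V(L')$.

Suppose $u=\supp\be'\setminus V(D)\neq0$. Proposition \ref{overlap} gives a conjugate $\pi''$ with $W''\ind_{M_0}D$, $W'D\ind_{M_0}L''$, $u\not\perp\supp\be''$ and $\be'\wedge V(W'')\leq\be''$. Take $\pi^*$ from $(*)$. By domination, $W^*\ind_{L^*}DX$, and so $W^*\ind_{M_0}D$. Hence an automorphism over $\acl(D)$ takes $\pi''$ to $\pi^*$. Replace $\pi'$ by its image, and then move it over $\acl(DW^*)$ so that $W'\ind_{DW^*}X$. Now $W'\ind_DL^*$ and $W'W^*\ind_{DL^*}X$, so $W'\ind_DX$. Thus the type of $W'$ over $\acl(D)\cup X$ has not changed. Replace $D$ by $DW^*$ and $\bff$ by $\bff\vee\be^*$. The three conditions persist, since $V(DW^*)=V(D)\vee V(W^*)$.

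At limits take the unions of the sets and of the types, and the join of the colorings. The conditions persist by Proposition \ref{V}(3), since $D$ is the union of an $M_0$-independent family. The ideals $\supp\be'\wedge V(W^*)$ arising at the various steps are non-zero and pairwise orthogonal. As $W'$ is small, the process stops after at most $\mu$ steps. At that point $\be'\leq\bff\leq\bd$.

Since $X\dom_MP$, the tuple $a'$ realizes $t|P$. By Proposition \ref{realize}(1) we may move $a'$ into $N$, keeping its types over $P$ and over $D$. By saturation we may then move $W'$ into $N$ over $Da'$. Now $\pi'$ occurs, $L'\subseteq M$, and $W'\ind_{L'}M$. So a prime model $H\subseteq N$ over $MW'$ has $Q(H)=\supp\be'$, and it is admissible for $(M,a')$. Finally, $z\leq V_P(c)$ meets $\supp\be'\leq V_P(a')$, so $a'$ forks with $c$ over $P$.\qed

At a step, take $a_i=a'$ from Subclaim \ref{rootstep}, and take $N_i$ from Proposition \ref{hull}. After at most $|T|$ steps applied to the same $c$, we have $c\in P$.

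Enumerate each distinguished set in the order type of its cardinality. In round $j<\aleph_\alpha$, put into $P$ the $j$-th element of every distinguished set that has one. Each round takes at most $\nu$ steps, so all stages of round $j$ are good, with $\rho=\nu+|j|$. In the end $P$ contains a dense subset of $N$, so $P=N$.

Let $N'\subseteq N$ be any model containing $M$ and all the $N_i$. Then $s(N')\leq[N]=[M]\vee\bigvee_i[N_i]$, and $s(N')\wedge[N_i]\leq s(N_i)\leq[M]$. On the other hand $s(N')\perp M$, since $X\dom_MN$. Hence $s(N')=0$ and $N'=N$. So $N$ is minimal, and therefore also prime, over $M\cup\bigcup_iN_i$.\qed

\noindent\textbf{Proof of Theorem \ref{main}.} Assume that 1) fails, and let $\gamma$ be as in Proposition \ref{shallow}. We prove the following by induction on $\xi$, for all $N$ as above: if $|A|\leq\nu$ and $\tp(N/M)\leq\Delta_\xi$ for every model $M$ with $A\subseteq M\subseteq N$, then $N$ has $\nu$-rank at most $\xi$ over $A$.

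Apply Proposition \ref{root}. If $M'$ is a model with $Ma_i\subseteq M'\subseteq N_i$, then
$$\tp(N_i/M')\leq[M']\setminus[M]\leq V_M(a_i)\leq\Delta_\zeta$$
for some $\zeta<\xi$ depending only on $i$. By induction, $N_i$ has $\nu$-rank less than $\xi$ over $Ma_i$, and hence over $M$. This completes the induction. Taking $\xi=\gamma$ and $A=\emptyset$ gives the first part of 2).

Let $f(\xi)$ be the number of isomorphism types of such models $N$, with an enumerated subset $A$ of size at most $\nu$ over which $N$ has $\nu$-rank at most $\xi$. By stationarity, primeness and minimality, such a pair is determined by the type of an enumeration of $M$ and the number of $N_i$ of each isomorphism type over $M$. Each of these numbers is at most $\aleph_\alpha$, so it has at most $\nu$ possible values. Hence
$$f(\xi)\leq2^\nu\cdot\nu^{\sum_{\zeta<\xi}f(\zeta)},$$
and by induction $f(\xi)\leq\beth_{\xi+1}(\nu)$.\qed

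We end with two special cases.

\begin{corollary}
Suppose that no non-algebraic type is orthogonal to $\emptyset$. Then every $\mu^+$-saturated model of density character at most $\aleph_\alpha$ is prime and minimal over $M\cup I$, for a model $M$ of size at most $(|\alpha|+2)^\mu$ and an $M$-independent set $I$ of finite tuples.
\end{corollary}

\proof Here $[M]=1$ and $V_M(A)=0$ for all $M$ and $A$. So the statements of Section 3 used in this section hold trivially, with $\gamma=1$. Apply Proposition \ref{root} and let $I$ be the set of the $a_i$. If $MI\subseteq N'\subseteq N$ for a model $N'$, then $\tp(N/N')\perp M$, so $N'=N$.\qed

\begin{corollary}
Let $T$ be a complete stable first order theory in a language of any cardinality, and let $\mu=2^{|T|}$. Either $T$ has $2^\lambda$ non-isomorphic $\mu^+$-saturated models in every sufficiently large cardinality $\lambda=\lambda^\mu$, or there is $\delta<\mu^+$ such that, for every $\alpha$, it has at most $\beth_\delta(|\alpha|+|T|)$ of them in cardinality $\aleph_\alpha$.
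\end{corollary}

\proof Apply Theorem \ref{main}, noting that $(|\alpha|+2)^\mu\leq\beth_2(|\alpha|+|T|)$.\qed

\end{document}
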